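\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cw}{2\mathrm{CW}}
\newcommand{\cws}{2\mathrm{CW}^{s}}
\newcommand{\pres}{\mathcal P}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

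\begin{document}

\title[TQFTs on 2-dimensional CW-complexes and simple homotopy]{TQFTs on the bordism category of 2-dimensional CW-complexes and simple homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bobtcheva showed that unimodular cocommutative Hopf algebras classify TQFTs on 2-equivalence classes of 2-complexes. We prove that, in any linear category with finitely generated Hom modules, they classify TQFTs on simple homotopy classes. Hence no such TQFT detects a counterexample to the generalized Andrews--Curtis conjecture. We also determine exactly what these theories detect: two bordisms have the same value in all of them if and only if they have the same profinite simple homotopy type. The same holds for Hilbert space representations in which isomorphisms act unitarily. On the way we prove the relativised finitary Andrews--Curtis conjecture of Borovik, Lubotzky and Myasnikov.
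\end{abstract}

\maketitle

\section*{Introduction}

Two finite 2-complexes are \textsl{2-equivalent} if they are connected by homotopies of attaching maps and by expansions and collapses of cells of dimension at most two. According to the \textsl{generalized Andrews--Curtis (AC) conjecture}, simple homotopy equivalent 2-complexes are always 2-equivalent \cite{AC65,HMS93}. The difference between the two relations disappears after wedging with enough copies of $S^2$. For this reason Quinn proposed to look for counterexamples with topological quantum field theories that vanish on $S^2$, and constructed such theories \cite{Qu92,Qu95}.

Let $\cw$ be the category whose objects are wedges of circles and whose morphisms are 2-equivalence classes of 2-dimensional bordisms. By a \textsl{TQFT} we mean a symmetric monoidal functor on such a bordism category. Bobtcheva \cite{Bo23} proved that $\cw$ is freely generated by a unimodular cocommutative Hopf algebra, so that TQFTs $\cw\to\C$ correspond to Hopf algebras of this kind in $\C$. Constructing new ones is suggested in \cite{BBDP23} as a way to test potential counterexamples.

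Here we strengthen this classification for the targets that are used in practice. Let $\cws$ be the quotient of $\cw$ by simple homotopy equivalence relative to the boundary. We say that a category is \textsl{of finite type} if all its finitely generated subcategories are residually finite (Definition~\ref{ft/def}). This is the case for finitely generated modules over any commutative ring, and for any linear category with finitely generated Hom modules. The characteristic is arbitrary, and the category need not be semisimple or abelian.

\begin{maintheorem}\label{A/thm}
Let $\C$ be a symmetric monoidal category of finite type, or the category of all modules over a commutative ring. Then every TQFT $\cw\to\C$ factors through $\cws$. Consequently, evaluation at $S^1$ identifies isomorphism classes of TQFTs $\cws\to\C$ with isomorphism classes of unimodular cocommutative Hopf algebras in $\C$.
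\end{maintheorem}

Thus none of these Hopf algebras can detect a counterexample to the generalized AC conjecture, and neither can Quinn's theories (Remark~\ref{quinn/rmk}). The word ``simple'' cannot be omitted: there are homotopy equivalent bordisms that a TQFT of finite type does distinguish (Appendix~\ref{example/sec}).

Theorem~\ref{A/thm} follows from a complete description of the information that such theories carry. Call two bordisms \textsl{profinitely simple homotopy equivalent} if their fundamental groups have isomorphic profinite completions and their chain complexes over all the resulting finite group rings are simply equivalent, everything relative to the boundary (Definition~\ref{psh/def}).

\begin{maintheorem}\label{B/thm}
Let $P,Q$ be morphisms of $\cw$ with the same source and target, and let $\K$ be a field. The following are equivalent.
\begin{enumerate}
\item[(a)] $P$ and $Q$ are profinitely simple homotopy equivalent.
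\item[(b)] $Z(P)=Z(Q)$ for every functor $Z$ from $\cw$ to a category of finite type.
\item[(c)] $Z(P)=Z(Q)$ for every functor $Z$ from $\cw$ to Hilbert spaces and bounded operators that sends isomorphisms to unitary operators.
\item[(d)] $Z(P)=Z(Q)$ for every TQFT $Z$ with values in a $\K$-linear symmetric monoidal category with finite-dimensional Hom spaces.
\end{enumerate}
\end{maintheorem}

The functors in (b) and (c) need not be monoidal, and the Hilbert spaces may have infinite dimension.

Several special classes of invariants were already known to be unsuitable for the AC problem. M\"uller \cite{Mu00} excluded invariants that come from a representation of the free group in which every word has order $p$; see \cite[\S1.1]{BM03}. Bobtcheva and Quinn \cite{BQ05} showed that reductions of modular invariants of 4-thickenings depend only on homology when the Euler characteristic is at least one. The result closest to ours is due to Khovanov, Krushkal and Nicholson \cite{KKN24}: unitary TQFTs, and semisimple ones over an algebraically closed field, do not separate closed complexes with the same fundamental group and Euler characteristic. Their proof exhibits the difference of two complexes as a nilpotent element of a commutative algebra, so it does not apply to theories whose state algebras contain nilpotents.

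Our argument is different. The value of a functor on a presentation turns out to depend continuously on the relators, for the profinite topology. This reduces the problem to the following statement about AC-moves on tuples of group elements.

\begin{maintheorem}\label{C/thm}
Let $N$ be a finite normal subgroup of a group $\Gamma$, and let $m\geq2$. Two $m$-tuples with normal closure $N$ are AC-equivalent in $\Gamma$ if and only if their images are AC-equivalent in $\Gamma/[N,N]$.
\end{maintheorem}

Borovik, Lubotzky and Myasnikov \cite{BLM05} proved this when $N=\Gamma$, when $N$ is perfect, and when $m$ exceeds the minimal number of normal generators of $N$. The remaining case is their \textsl{relativised finitary AC conjecture}, which to our knowledge was open. It is needed here, since we have no redundant relators at our disposal.

We do not remove the hypothesis on $\C$ from Theorem~\ref{A/thm}. As the case $\C=\cw$ shows, the statement for all $\C$ is equivalent to the generalized AC conjecture relative to a wedge of circles, which we neither prove nor disprove. For TQFTs valued in vector spaces, as opposed to the larger class in (d), we obtain only the implication starting from (a).

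\smallskip
\textsl{Organization.} Section~\ref{prelim/sec} collects definitions and standard facts. Theorem~\ref{C/thm} is proved in Section~\ref{finite/sec}. In Section~\ref{approx/sec} we deduce that profinitely simple homotopy equivalent bordisms have arbitrarily close presentations, and in Section~\ref{functors/sec} we show that the functors in (b) and (c) cannot separate such bordisms. Section~\ref{quotients/sec} constructs enough finite quotients of $\cw$ for the converse and completes the proofs of Theorems~\ref{A/thm} and~\ref{B/thm}. Appendix~\ref{example/sec} contains the example mentioned above.

\section{Preliminaries on relative presentations}\label{prelim/sec}

\subsection{The category $\pres$}
We write $F(T)$ for the free group on $T$ and $\ncl{\,\cdot\,}$ for normal closure. For a group $\Gamma$, the \textsl{AC-moves} on $R=(R_1,\dots,R_m)\in\Gamma^m$ replace one entry $R_i$ by
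\[
R_i^{-1},\qquad R_jR_i\quad(j\neq i),\qquad\text{or}\qquad gR_ig^{-1}\quad(g\in\Gamma).
\]
Tuples related by a sequence of moves are \textsl{AC-equivalent in $\Gamma$}, written $R\sim S$. Moves preserve the normal closure of a tuple, and they lift along surjective homomorphisms. By a sequence of moves one can multiply an entry, on either side, by any element of the normal closure of the other entries.

A \textsl{relative presentation} $P=\langle A_1,A_2;B\mid R\rangle$ consists of disjoint finite sets $A_1,A_2,B$, the first two ordered, and a finite tuple $R$ in $F(A\sqcup B)$, where $A=A_1\sqcup A_2$. The generators in $A$ are \textsl{external} and those in $B$ are \textsl{internal}. We denote by $\pi_P$ the presented group, by $X_P$ the presentation complex, and by $Y\subset X_P$ the wedge of the circles indexed by $A$.

The category $\pres$ has the natural numbers as objects. Its morphisms $|A_1|\to|A_2|$ are relative presentations up to renaming, AC-moves on $R$, and \textsl{stabilization}, which adds a new internal generator $b$ and a relator $bu^{-1}$ with $u$ a word in the old generators. In particular, an internal generator that occurs exactly once in some relator can be eliminated by substitution. Composition and product are given by
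\begin{align*}
\langle A_2,A_3;B'\mid R'\rangle\circ\langle A_1,A_2;B\mid R\rangle&=\langle A_1,A_3;B\sqcup A_2\sqcup B'\mid R,R'\rangle,\\
\langle A_1,A_2;B\mid R\rangle\otimes\langle A_1',A_2';B'\mid R'\rangle&=\langle A_1\sqcup A_1',A_2\sqcup A_2';B\sqcup B'\mid R,R'\rangle .
\end{align*}
In the next statement, a Hopf algebra is \textsl{unimodular} if it is equipped with a two-sided integral element and a two-sided integral form whose composite is the identity of the unit object.

\begin{theorem}[{\cite[Sections 2--4]{Bo23}}]\label{bob/thm}
The assignment $P\mapsto(X_P,Y)$ is a symmetric monoidal equivalence $\pres\to\cw$. These categories are rigid, and are freely generated as symmetric monoidal categories by a unimodular cocommutative Hopf algebra with underlying object $S^1$.
\end{theorem}

We identify $\cw$ with $\pres$ from now on. Simple homotopy equivalence relative to $Y$ is compatible with gluing, by the sum formula for Whitehead torsion \cite{Co73}. So $\cws$ is a symmetric monoidal quotient of $\pres$.

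\subsection{Chain complexes over finite group rings}\label{chains/sec}
Let $G$ be a finite group, $k\geq2$ and $\Lambda=(\Z/k)[G]$. Modules are left modules, and $\Wh(\Lambda)$ is the quotient of $K_1(\Lambda)$ by the image of $\pm G$. Since $\Lambda$ is semilocal, the elementary groups $E_r(\Lambda)$ have the following properties \cite[Chapter V]{Ba68}, \cite{Va69}.
\begin{enumerate}
\item[(K1)] For $r\geq2$, the group $E_r(\Lambda)$ acts transitively on the unimodular vectors of $\Lambda^r$.
\item[(K2)] For $r\geq3$, the kernel of $GL_r(\Lambda)\to K_1(\Lambda)$ is $E_r(\Lambda)$.
\end{enumerate}

\begin{definition}
An \textsl{$A$-complex} is a chain complex of finitely generated based free $\Lambda$-modules
\[
D\colon\quad D_2\longrightarrow D_1=\Lambda^A\oplus\Lambda^B\longrightarrow D_0=\Lambda .
\]
Its quotient by the subcomplex $\Lambda^A\to\Lambda$ is denoted by $\bar D=(D_2\to\Lambda^B)$. A \textsl{simple equivalence} $f\colon D\to D'$ is a chain map that is the identity on $\Lambda^A\to\Lambda$ and induces a homotopy equivalence $\bar f\colon\bar D\to\bar D'$ with zero torsion in $\Wh(\Lambda)$.
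\end{definition}

Torsion is invariant under chain homotopy, and additive under composition and in based short exact sequences \cite{Co73}. A simple equivalence has a homotopy inverse relative to $\Lambda^A\to\Lambda$, which is again a simple equivalence. So we obtain an equivalence relation. It is preserved by the changes of rings induced by a surjection $G'\to G$ and a divisibility $k\mid k'$.

Let $F=F(A\sqcup B)$ and let $\rho\colon F\to G$ be a homomorphism. The \textsl{Fox derivative} $d\colon F\to\Lambda^{A\sqcup B}$ sends each generator $g$ to the basis vector $e_g$ and satisfies $d(uv)=du+\rho(u)\,dv$. Put $\partial_1e_g=\rho(g)-1$. If $\rho$ is onto, with kernel $U$, then $d$ induces an isomorphism of $\Lambda$-modules
\begin{equation}\label{fox/eq}
U/[U,U]U^k\ \xrightarrow{\ \cong\ }\ \ker\partial_1 ,
\end{equation}
because both sides are the first homology of the Cayley graph of $G$ with coefficients in $\Z/k$.

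For any $\rho\colon\pi_P\to G$, the cellular chain complex of $X_P$ with coefficients in $\Lambda$ is the $A$-complex
\[
C(P,\rho)\colon\quad\Lambda^m\xrightarrow{\ e_i\mapsto dR_i\ }\Lambda^{A\sqcup B}\xrightarrow{\ \partial_1\ }\Lambda .
\]
A simple homotopy equivalence $X_P\to X_Q$ relative to $Y$ induces an isomorphism $\pi_P\cong\pi_Q$ fixing $A$, and simple equivalences between the corresponding $A$-complexes. This applies in particular to AC-moves and stabilizations.

\begin{definition}\label{psh/def}
Relative presentations $P,Q$ with the same external generators are \textsl{profinitely simple homotopy equivalent}, written $P\approx Q$, if there is an isomorphism of profinite completions $\hat\pi_P\cong\hat\pi_Q$ fixing $A$ with the following property. For every finite continuous quotient $G$ of this group and every $k\geq2$, the complexes $C(P,\rho_P)$ and $C(Q,\rho_Q)$ are simply equivalent over $(\Z/k)[G]$, where $\rho_P,\rho_Q$ are the induced maps to $G$.
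\end{definition}

By the preceding paragraph, $\approx$ is a relation on morphisms of $\pres$, and simple homotopy equivalence relative to $Y$ implies it.

\subsection{Categories of finite type}

\begin{definition}\label{ft/def}
A category is \textsl{of finite type} if, in every subcategory $\mathcal D$ generated by finitely many morphisms, any two distinct parallel morphisms are separated by a functor from $\mathcal D$ to a category with finite Hom sets.
\end{definition}

The following is Mal'cev's argument \cite{Ma40} for the residual finiteness of linear groups.

\begin{lemma}\label{malcev/lem}
Let $\K$ be a commutative ring. The category of finitely generated $\K$-modules is of finite type, and so is every $\K$-linear category with finitely generated Hom modules.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be generated by finitely many maps between finitely generated modules $M_i$. Choose finite generating sets of the $M_i$ and matrices representing the given maps, and let $\K_0$ be the subring generated by their entries. The $\K_0$-spans $M_i^0$ of the generating sets are preserved by $\mathcal D$, and restriction to them is faithful. By Krull's intersection theorem, each nonzero element of $M_i^0$ survives in $M_i^0/\mathfrak m^tM_i^0$ for some maximal ideal $\mathfrak m\subset\K_0$ and some $t$. These quotients are finite, since $\K_0$ is a finitely generated ring. They provide the required functors.

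The second statement follows from the first by applying the faithful functor $\bigoplus_X\Hom(X,-)$, where $X$ runs over the finitely many objects of $\mathcal D$.
\end{proof}

\section{Andrews--Curtis moves in a finite normal subgroup}\label{finite/sec}

In this section we prove Theorem~\ref{C/thm}. As in \cite{BLM05}, we argue by induction, factoring out a minimal normal subgroup. The proof is short because this subgroup is chosen inside the normal closures of two different entries.

\begin{proof}[Proof of Theorem~\ref{C/thm}]
The ``only if'' part is clear. Let $R,S\in\Gamma^m$ have normal closure $N$ and AC-equivalent images in $\Gamma/[N,N]$. We show that $R\sim S$ by induction on $|[N,N]|$. There is nothing to prove if $N$ is abelian, so suppose it is not.

We may assume that
\begin{equation}\label{two/eq}
[\ncl{S_i},\ncl{S_j}]\neq1\quad\text{for some }i\neq j .
\end{equation}
Indeed, if all these commutator subgroups are trivial, then some $\ncl{S_i}$ is nonabelian, so some conjugate $g$ of $S_i$ does not commute with $S_i$. Take any $j\neq i$. Since $g$ commutes with $S_j$, it does not commute with $S_iS_j$. Thus \eqref{two/eq} holds after the move $S_j\mapsto S_iS_j$.

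Let $M$ be a minimal nontrivial normal subgroup of $\Gamma$ contained in $[\ncl{S_i},\ncl{S_j}]$. As $M\subset[N,N]$, the induction hypothesis applies in $\Gamma/M$. Lifting the moves, we get a tuple $T\sim R$ with $T\equiv S\pmod M$. The normal closure of $T$ is $N$. It remains to show that $T\sim S$.

\smallskip
\noindent\textsl{Case 1: $M$ is central in $N$.}
For every tuple $T'\equiv S\pmod M$ we have
\[
M\subset[\ncl{S_i},\ncl{S_j}]=[\ncl{T'_i},\ncl{T'_j}]\subset\ncl{T'_i}\cap\ncl{T'_j}.
\]
So any one entry of $T'$ can be multiplied by any element of $M$. Changing the entries one at a time, we pass from $T$ to $S$.

\smallskip
\noindent\textsl{Case 2: $M$ is not central in $N$.}
Call $g\in\Gamma$ \textsl{active} if it does not centralize $M$. For active $g$, the group $[M,\ncl g]$ is a nontrivial normal subgroup of $\Gamma$ contained in $M\cap\ncl g$. Hence $M\subset\ncl g$ by minimality. The centralizer of $M$ is normal and does not contain $N$, so every tuple with normal closure $N$ has an active entry.

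The product of an active and an inactive element is active. Hence, after applying one move to both $S$ and $T$ if necessary, we may assume that $S$ has two active entries. We still have $T\equiv S\pmod M$. Let $T_l$ be an active entry of $T$. Since $M\subset\ncl{T_l}$, we can replace $T_h$ by $S_h$ for all $h\neq l$. At least one of these $S_h$ is active, and we use it to replace $T_l$ by $S_l$.
\end{proof}

The conjecture in \cite{BLM05} concerns a finite group $N$ with a group of operators $\Omega$. It is the case $\Gamma=N\rtimes\Omega$ of the theorem.

\section{Approximation of relative presentations}\label{approx/sec}

When $A_1,A_2$ and $B$ are fixed and $F=F(A\sqcup B)$, we write $P_R=\langle A_1,A_2;B\mid R\rangle$ for $R\in F^m$.

Simple homotopy equivalent complexes are known to admit presentations whose relators differ by commutators of consequences of the relators \cite{Qu85,HMS93}. We carry out a version of that argument over finite rings and then remove the commutators by Theorem~\ref{C/thm}. It is essential that $B$ and $m$ below do not depend on $K$.

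\begin{proposition}\label{approx/prop}
Suppose that $P\approx Q$. Then there are a finite set $B$ and an integer $m$ with the following property. For every normal subgroup $K$ of finite index in $F=F(A\sqcup B)$, there exist $R,S\in F^m$ such that
\[
P=P_R\ \text{ and }\ Q=P_S\ \text{ in }\pres,\qquad R\equiv S\pmod K .
\]
\end{proposition}

\begin{proof}
\textsl{Common generators.}
Let $P$ have internal generators $B'$ and relators $R'$, and let $Q$ have internal generators $B''$ and relators $S'$. Comparing Euler characteristics over $\Z/2$ gives $|R'|-|B'|=|S'|-|B''|$. Put
\[
B=B'\sqcup B'',\qquad m=|R'|+|B''|=|S'|+|B'| .
\]
After stabilizing, we may assume that $m\geq3$.

Identify $\hat\pi_P$ and $\hat\pi_Q$ with one group $\hat\pi$ as in Definition~\ref{psh/def}. Every element of $A\sqcup B$ has an image in $\hat\pi$. Let $\hat N$ be the kernel of the resulting surjection $\hat F\to\hat\pi$. For $b\in B''$, choose $u_b$ in the closure of $F(A\sqcup B')$ in $\hat F$ with the same image in $\hat\pi$ as $b$. The quotient of $\hat F$ by the closed normal closure of $R'$ and the elements $bu_b^{-1}$ is $\hat\pi_P$. So this closed normal closure is $\hat N$. Choose likewise elements $v_b$ in the closure of $F(A\sqcup B'')$, for $b\in B'$.

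Now let $K$ be given. Let $\Gamma=F/K$, let $N$ be the image of $\hat N$ in $\Gamma$, and put
\[
G=\Gamma/N,\qquad U=\ker(F\to G),\qquad k=2|\Gamma|,\qquad L=K\cap[U,U]U^k .
\]
The subgroup $L$ is normal of finite index in $F$. Let $G'$ be the quotient of $F/L$ by the image of $\hat N$. Then $G'$ and $G$ are finite continuous quotients of $\hat\pi$, and $G'$ maps onto $G$.

Replace each $u_b$ by an element of $F(A\sqcup B')$ with the same image in $F/L$, and each $v_b$ by such an element of $F(A\sqcup B'')$. Set
\[
R=\bigl(R',(bu_b^{-1})_{b\in B''}\bigr),\qquad S=\bigl(S',(bv_b^{-1})_{b\in B'}\bigr).
\]
Then $P_R$ and $P_S$ are stabilizations of $P$ and $Q$, and
\begin{equation}\label{kernel/eq}
\ncl R L=\ncl S L=\ker(F\to G') .
\end{equation}
In particular, the images of $R$ and $S$ in $\Gamma$ both have normal closure $N$.

\smallskip
\noindent\textsl{Normalizing the chain map.}
By hypothesis, there is a simple equivalence $f'$ from the complex of $P_R$ to that of $P_S$ over $(\Z/k)[G']$. The two complexes coincide in degrees $0$ and $1$, and $f_0'=\id$. So $f'_1(e_b)-e_b$ is a cycle for each $b\in B$. By \eqref{fox/eq} and \eqref{kernel/eq}, it equals $dw_b$ for some $w_b\in\ncl SL$.

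Let $f$ be the reduction of $f'$ to $\Lambda=(\Z/k)[G]$. Over $\Lambda$, the Fox derivative vanishes on $L\subset[U,U]U^k$. Hence $f_1(e_b)-e_b$ is a linear combination of the $dS_j$, that is, a boundary. Choose a linear map $h$ from degree $1$ to degree $2$ that vanishes on $\Lambda^A$ and satisfies $\partial h=f_1-\id$. Replacing $f$ by the homotopic map $f-\partial h-h\partial$, we may assume that $f_1=\id$.

Then $f_2$ is an isomorphism, and its matrix $\Phi\in GL_m(\Lambda)$ has trivial class in $\Wh(\Lambda)$. The chain map condition reads
\begin{equation}\label{phi/eq}
dR_i=\sum_j\Phi_{ij}\,dS_j .
\end{equation}

\smallskip
\noindent\textsl{Realizing the matrix by moves.}
The surjection $U\to N$ induces a map of $\Lambda$-modules $U/[U,U]U^k\to N/[N,N]$. By \eqref{fox/eq} and \eqref{phi/eq}, we have $R_i=\sum_j\Phi_{ij}S_j$ in $N/[N,N]$. By (K2), the matrix $\Phi$ is a product of a matrix $\diag(\pm g,1,\dots,1)$ and of elementary matrices whose off-diagonal entry has the form $\pm g$, with $g\in G$. Each of these acts on tuples in $N/[N,N]$ as a sequence of AC-moves of $\Gamma/[N,N]$.

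By Theorem~\ref{C/thm}, the images of $R$ and $S$ are therefore AC-equivalent in $\Gamma$. Lifting the moves to $F$ changes $R$ into a tuple congruent to $S$ modulo $K$, and does not change the morphism $P_R$.
\end{proof}

\section{Continuity of functors on $\pres$}\label{functors/sec}

We now show that condition (a) of Theorem~\ref{B/thm} implies (b) and (c). The starting point is that all the dependence of $P_R$ on its relators can be placed in a group action.

\begin{lemma}\label{theta/lem}
Fix $A_1,A_2,B$ and $m$. Put $n_i=|A_i|$ and $n=|A|+|B|+m$. There are morphisms $\iota\colon n_1\to n$ and $\kappa\colon n\to n_2$ in $\pres$, and a homomorphism $\theta\colon F^m\to\operatorname{Aut}_{\pres}(n)$, such that
\[
P_R=\kappa\circ\theta_R\circ\iota\qquad\text{for all }R\in F^m .
\]
\end{lemma}

\begin{proof}
Order the set $W=A\sqcup B\sqcup\{y_1,\dots,y_m\}$ and use primes to denote disjoint copies. With $j$ running from $1$ to $m$, define
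\begin{align*}
\iota&=\langle A_1,W';\emptyset\mid a'a^{-1}\ (a\in A_1),\ y_j'\rangle,\\
\theta_R&=\langle W,W';\emptyset\mid g'g^{-1}\ (g\in A\sqcup B),\ (y_j')^{-1}R_jy_j\rangle,\\
\kappa&=\langle W,A_2';\emptyset\mid a'a^{-1}\ (a\in A_2),\ y_j\rangle .
\end{align*}
Then $\theta_1$ is the identity. Eliminating the internal generators of $\theta_S\circ\theta_R$ gives $\theta_{SR}$.

In $\kappa\circ\theta_R\circ\iota$, eliminate the duplicate copies of $A\sqcup B$. Then use the remaining relators of $\iota$ to set the incoming $y_j$ equal to $1$, and those of $\theta_R$ to set the outgoing $y_j'$ equal to $R_j$. The last $m$ relators of $\kappa$ become $R_1,\dots,R_m$, and what is left is $P_R$.
\end{proof}

\begin{proposition}\label{ft/prop}
If $P\approx Q$ and $Z$ is a functor from $\pres$ to a category of finite type, then $Z(P)=Z(Q)$.
\end{proposition}

\begin{proof}
Take $B$ and $m$ from Proposition~\ref{approx/prop}. Let $\mathcal D$ be the subcategory generated by $Z(\iota)$, $Z(\kappa)$ and the $Z(\theta_s)$, where $s$ runs over a finite symmetric generating set of $F^m$. It contains every $Z(P_R)$, hence $Z(P)$ and $Z(Q)$.

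Let $\phi$ be a functor from $\mathcal D$ to a category with finite Hom sets. Then $R\mapsto\phi Z(\theta_R)$ is a homomorphism from $F^m$ to a finite group. It is therefore trivial on $K^m$ for some normal subgroup $K$ of finite index in $F$. Choosing $R$ and $S$ for this $K$ as in Proposition~\ref{approx/prop}, we get
\[
\phi Z(P)=\phi Z(P_R)=\phi Z(P_S)=\phi Z(Q).
\]
Since $\phi$ is arbitrary, $Z(P)=Z(Q)$.
\end{proof}

An infinite-dimensional unitary representation of $F^m$ need not have anything to do with finite quotients. In our situation, invariance under stabilization forces the relevant matrix coefficients to be continuous all the same.

\begin{proposition}\label{hilb/prop}
Let $Z$ be a functor from $\pres$ to Hilbert spaces and bounded operators that sends isomorphisms to unitary operators. If $P\approx Q$, then $Z(P)=Z(Q)$.
\end{proposition}

\begin{proof}
Take $B$ and $m$ from Proposition~\ref{approx/prop}. Fix $\xi\in Z(n_1)$ and $\eta\in Z(n_2)$, and put $f(R)=\langle Z(P_R)\xi,\eta\rangle$ for $R\in F^m$. By that proposition, it suffices to show that $f$ is uniformly continuous for the profinite topology.

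Add one internal generator $b$, put $F^+=F*\langle b\rangle$, and apply Lemma~\ref{theta/lem} with $m+1$ relators. We obtain a unitary representation $\sigma=Z\circ\theta$ of $(F^+)^m\times F^+$, and vectors $v=Z(\iota)\xi$ and $w=Z(\kappa)^*\eta$. For $u\in F$ and $l\in\ncl{bu^{-1}}^m$, the presentation with relators $(lR,bu^{-1})$ is equal to $P_R$ in $\pres$. Hence
\begin{equation}\label{avg/eq}
f(R)=\langle\sigma(R,bu^{-1})v,\ \sigma(l,1)^{-1}w\rangle .
\end{equation}
For $g\in F^+$, let $p_g$ be the orthogonal projection onto the vectors fixed by $\ncl g^m\times1$. The vector $p_gw$ lies in the closed convex hull of the orbit of $w$ under this group, being its element of least norm. So \eqref{avg/eq} gives
\begin{equation}\label{proj/eq}
f(R)=\langle\sigma(R,bu^{-1})v,\ p_{bu^{-1}}w\rangle\qquad\text{for all }u\in F,\ R\in F^m .
\end{equation}

The subgroups $\ncl g^m\times1$ are normal. Hence the $p_g$ commute with $\sigma$, and therefore with each other. Let $\mathsf E$ be their joint spectral measure on the compact space of subsets $M\subset F^+$, so that $p_g=\mathsf E\{M:g\in M\}$. We have
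\[
p_1=1,\qquad p_{hgh^{-1}}=p_g,\qquad p_gp_h\leq p_{gh^{-1}} .
\]
Thus $\mathsf E$ is concentrated on the normal subgroups of $F^+$. Put $\mu=\|\mathsf E(\cdot)w\|^2$ and fix $\epsilon>0$.

There are only countably many normal subgroups of finite index. Choose a finite set $\Omega_0$ of them such that the others have total $\mu$-measure less than $\epsilon^2/2$. Let $\Omega_\infty$ be the set of normal subgroups of infinite index. We claim that some $u\in F$ satisfies
\begin{equation}\label{small/eq}
\mu\{M\in\Omega_\infty: bu^{-1}\in M\}<\epsilon^2/2 .
\end{equation}
Indeed, for $M\in\Omega_\infty$, the set $\{u\in F:bu^{-1}\in M\}$ is either empty or a coset of $M\cap F$. In the second case $F/(M\cap F)\cong F^+/M$ is infinite. The lazy simple random walk on an infinite group is at any given element with probability tending to zero. So, if $u_t$ is the lazy simple random walk on $F$, then $\operatorname{Prob}(bu_t^{-1}\in M)\to0$ for every $M\in\Omega_\infty$. Integrating over $M$ and using dominated convergence proves the claim.

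For $u$ as in \eqref{small/eq}, write
\[
p_{bu^{-1}}w=w_0+w_1,\qquad w_0=\mathsf E(\Omega_0)\,p_{bu^{-1}}w,\qquad\text{so that }\|w_1\|<\epsilon .
\]
Let $K=F\cap\bigcap_{M\in\Omega_0}M$, a normal subgroup of finite index in $F$. For $g\in K$ we have $\mathsf E(\Omega_0)\leq p_g$, so $w_0$ is fixed by $K^m\times1$. By \eqref{proj/eq}, it follows that $|f(R)-f(S)|\leq2\epsilon\|v\|$ whenever $R\equiv S\pmod K$.
\end{proof}

\begin{remark}
The functor $n\mapsto\ell^1\bigl(\bigsqcup_r\Hom_{\pres}(r,n)\bigr)$ is faithful and sends isomorphisms to isometries. So the analogue of Proposition~\ref{hilb/prop} for Banach spaces is false (see Remark~\ref{higman/rmk}), and even its restriction to simple homotopy equivalent bordisms would imply the generalized AC conjecture.
\end{remark}

\section{The finite quotients $\pres_{G,k,c}$}\label{quotients/sec}

In this section we construct TQFTs that detect the profinite simple homotopy type, and finish the proofs of Theorems~\ref{A/thm} and~\ref{B/thm}. Fix a finite group $G$ and integers $k\geq2$ and $c\geq1$. Put $\Lambda=(\Z/k)[G]$. The \textsl{size} of an $A$-complex is
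\[
s(D)=|H_2(D)|\cdot|H_1(\bar D)| .
\]
It is invariant under simple equivalence.

\begin{lemma}\label{count/lem}
For each $A$, there are only finitely many simple equivalence classes of $A$-complexes of size at most $c$.
\end{lemma}

\begin{proof}
Let $s(D)\leq c$, let $r$ be the rank of $D_2$, and suppose that $|B|>c$. Then $r\geq2$, since otherwise $|H_1(\bar D)|\geq2^{|B|-1}\geq|B|>c$. Two distinct basis vectors $e_b,e_{b'}$ of $\Lambda^B$ have the same class in $H_1(\bar D)$. So some $x\in D_2$ has boundary $e_b-e_{b'}$ in $\bar D$. This $x$ is unimodular, and by (K1) it becomes a basis vector after an elementary change of basis.

The quotient of $D$ by the subcomplex $\Lambda x\to\Lambda\,\partial x$ is an $A$-complex with $B\smallsetminus\{b\}$ in place of $B$. The projection is a simple equivalence, because replacing $e_b$ by $e_b-e_{b'}$ is an elementary change of basis. Repeating this, we reach $|B|\leq c$. Then
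\[
|\Lambda|^r\leq|H_2(D)|\cdot|D_1|\leq c\,|\Lambda|^{|A|+c},
\]
so $r$ is bounded as well. There are finitely many complexes with $|B|$ and $r$ bounded.
\end{proof}

Let $D$ be an $(A_1\sqcup A_2)$-complex and $D'$ an $(A_2\sqcup A_3)$-complex. We call them \textsl{composable} if their differentials agree on $\Lambda^{A_2}$. In that case, their pushout along $\Lambda^{A_2}\to\Lambda$ is an $(A_1\sqcup A_3)$-complex $D'\circ D$, with $B\sqcup A_2\sqcup B'$ in the role of $B$.

\begin{lemma}\label{glue/lem}
The simple equivalence class of $D'\circ D$ depends only on those of $D$ and $D'$. Moreover, $s(D'\circ D)\geq\max\{s(D),s(D')\}$.
\end{lemma}

\begin{proof}
By symmetry, it is enough to consider $D$. There is a based short exact sequence
\[
0\longrightarrow\bigl(D_2'\to\Lambda^{A_2\sqcup B'}\bigr)\longrightarrow\overline{D'\circ D}\longrightarrow\bar D\longrightarrow0 .
\]
A simple equivalence $f$ with source $D$ extends by the identity of $D'$ to the pushouts. The extension induces the identity on the left term and $\bar f$ on the right term, so it is a simple equivalence. The sequence also shows that $H_1(\overline{D'\circ D})$ maps onto $H_1(\bar D)$. Finally, $H_2(D)\subset H_2(D'\circ D)$, since $D$ is a subcomplex and there are no chains of degree $3$.
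\end{proof}

For a morphism $P$ of $\pres$, define
\[
I(P)=\bigl\{[C(P,\rho)]\ :\ \rho\in\Hom(\pi_P,G),\ s(C(P,\rho))\leq c\bigr\},
\]
where brackets denote simple equivalence classes. This is well defined by Section~\ref{chains/sec}.

\begin{proposition}\label{quot/prop}
Identifying parallel morphisms with the same value of $I$ defines a symmetric monoidal quotient $\pres_{G,k,c}$ of $\pres$ with finite Hom sets.
\end{proposition}

\begin{proof}
A homomorphism $\pi_{P'\circ P}\to G$ is a pair of homomorphisms $\rho\colon\pi_P\to G$ and $\rho'\colon\pi_{P'}\to G$ that agree on $A_2$. They agree there exactly when $C(P,\rho)$ and $C(P',\rho')$ are composable, and then the complex of $P'\circ P$ is their composite. By Lemma~\ref{glue/lem}, the set $I(P'\circ P)$ consists of those classes of size at most $c$ that are composites of a class in $I(P)$ with a class in $I(P')$. Thus it is determined by $I(P)$ and $I(P')$.

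The same argument, with gluing along the empty set of generators, applies to $P\otimes P'$. So the relation is compatible with composition and product. Finiteness follows from Lemma~\ref{count/lem}.
\end{proof}

\begin{proposition}\label{conv/prop}
If $P$ and $Q$ have the same image in $\pres_{G,k,c}$ for all $G,k,c$, then $P\approx Q$.
\end{proposition}

\begin{proof}
For a finitely generated group $\pi$, let $\pi(j)$ be its quotient by the intersection of all normal subgroups of index at most $j$. These groups are finite, and $\hat\pi=\varprojlim\pi(j)$. Any homomorphism from $\pi$ to a group of the form $\pi'(j)$ factors through $\pi(j)$, because $\pi'(j)$ embeds in a product of groups of order at most $j$.

Fix $j\geq2$. Take $G=\pi_P(j)$ and $k=j!$. Let $\rho\colon\pi_P\to G$ be the projection and let $c=s(C(P,\rho))$. Since $I(P)=I(Q)$, there is $\rho'\colon\pi_Q\to G$ such that $C(Q,\rho')$ is simply equivalent to $C(P,\rho)$. Comparing differentials on $\Lambda^A$ shows that $\rho'$ and $\rho$ agree on $A$. The group $H_0(C(Q,\rho'))$ has order $k^{[G:\operatorname{im}\rho']}$, and $H_0(C(P,\rho))$ has order $k$. Hence $\rho'$ is onto, and it induces a surjection $\pi_Q(j)\to\pi_P(j)$. Exchanging $P$ and $Q$ shows that these two groups have the same order, so the surjection is an isomorphism.

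Let $T_j$ be the set of isomorphisms $\pi_Q(j)\to\pi_P(j)$ that fix $A$ and under which the complexes of $P$ and $Q$ over $(\Z/j!)[\pi_P(j)]$ are simply equivalent. We have shown that $T_j$ is nonempty. It is finite, and change of rings gives maps $T_{j+1}\to T_j$. So $\varprojlim T_j$ is nonempty, and any of its elements is an isomorphism $\hat\pi_Q\to\hat\pi_P$ fixing $A$. Every ring in Definition~\ref{psh/def} is a quotient of $(\Z/j!)[\pi_P(j)]$ for large $j$. Therefore this isomorphism has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B/thm}]
Condition (a) implies (b) and (c) by Propositions~\ref{ft/prop} and~\ref{hilb/prop}, and (b) implies (d) by Lemma~\ref{malcev/lem}.

Each of (c) and (d) implies that $P$ and $Q$ have the same image in every $\pres_{G,k,c}$. For (d), use the projection from $\pres$ to the $\K$-linearization of $\pres_{G,k,c}$. For (c), use the functor $n\mapsto\ell^2(\Hom_{\pres_{G,k,c}}(n_1,n))$, where $n_1$ is the source of $P$. In it isomorphisms permute an orthonormal basis, and $P$ sends the basis vector $\id_{n_1}$ to the class of $P$. Proposition~\ref{conv/prop} now gives (a).
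\end{proof}

\begin{proof}[Proof of Theorem~\ref{A/thm}]
Since $\pres$ is rigid, a TQFT with values in modules over a commutative ring takes values in dualizable, hence finitely generated, modules. By Lemma~\ref{malcev/lem}, we may therefore assume that $\C$ is of finite type. Simple homotopy equivalent bordisms satisfy $P\approx Q$, so by Proposition~\ref{ft/prop} every TQFT $\cw\to\C$ factors through $\cws$. The factorization is unique, because $\cw\to\cws$ is full and bijective on objects. The last assertion follows from Theorem~\ref{bob/thm}.
\end{proof}

\begin{remark}\label{quinn/rmk}
In Quinn's formulation \cite{Qu92,Qu95}, objects are finite graphs, a bordism contains the disjoint union of its source and target, and the product is disjoint union. Attaching collars $Y_i\times[0,1]$ along the source and the target gives a functor from $\cw$ to this category. It is not monoidal, but Theorem~\ref{B/thm}(b) does not require it to be. Graphs are dualizable in Quinn's category, so the state modules of his TQFTs are finitely generated. Hence the invariant that any such TQFT assigns to a closed connected 2-complex depends only on its profinite simple homotopy type. In particular, every contractible 2-complex has the same invariant as a point.
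\end{remark}

\begin{remark}\label{higman/rmk}
The relation $\approx$ is strictly coarser than simple homotopy equivalence. Higman's balanced presentation \cite{Hi51} defines an infinite group with no nontrivial finite quotient, and its matrix of exponent sums is invertible over $\Z$. So it is profinitely simple homotopy equivalent to the empty presentation. In particular, $\cw$ itself is not of finite type.
\end{remark}

\appendix
\section{Homotopy equivalent bordisms with different invariants}\label{example/sec}

We show that $\cws$ cannot be replaced in Theorem~\ref{A/thm} by the category of bordisms up to homotopy equivalence. The presentations are adapted from Lustig's examples of homotopy equivalent 2-complexes of different simple homotopy type \cite{Lu91}. What has to be checked here is that a single finite group ring tells them apart.

Let $A=\{x,y,z\}$ and $B=\emptyset$. Put $w=z^7$ and $w'=xwx^{-1}$, and let
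\[
R_1=S_1=y^3,\qquad R_2=S_2=yz^{10}y^{-1}z^{-5},\qquad R_3=ww'^{-1},\qquad S_3=w^2w'^2w^{-1}w'^{-3}.
\]

\begin{proposition}
The bordisms $P_R,P_S\colon3\to0$ are homotopy equivalent relative to $Y$, but are not profinitely simple homotopy equivalent. Hence they are distinguished by a TQFT as in Theorem~\ref{B/thm}\textup{(d)}.
\end{proposition}

\begin{proof}
The first two relators give $z^{40}=y^3z^{40}y^{-3}=z^5$, so $w^5=w'^5=1$. Clearly $R_3=1$ implies $S_3=1$. Conversely, suppose that $S_3=1$ and put $t=w^{-1}w'^2$. Then $w^3t^2=1$, so $w=t^6$ commutes with $t$. Hence $w$ commutes with $w'^2$ and with $w'$, and $S_3=1$ reduces to $w=w'$. Thus $R$ and $S$ present the same quotient $\pi$ of $F(A)$.

Over $\Z[\pi]$ we compute
\[
dS_3=(1+w-w^3)(dw-dw')=u\,dR_3,\qquad u=1+w-w^3,
\]
and $u$ is a unit with inverse $w-w^2+w^3$. So the identity of $Y$ extends to a map $X_{P_S}\to X_{P_R}$ with matrix $\diag(1,1,u)$ on the 2-chains of the universal covers. This map is a homotopy equivalence.

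Let $\zeta$ be a primitive fifth root of unity over $\mathbb F_7$. Its degree is $4$. The matrices
\[
x\mapsto\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad y\mapsto\begin{pmatrix}1&0\\0&2\end{pmatrix},\qquad z\mapsto\zeta\begin{pmatrix}1&1\\0&1\end{pmatrix}
\]
define a representation of $\pi$ with finite image $G$. The upper left entry gives a ring homomorphism $\chi\colon\Lambda=\mathbb F_7[G]\to\mathbb F_7(\zeta)$. Put $\omega=\chi(w)=\zeta^2$.

We claim that $\chi$ kills all coordinates of every 2-cycle $(\xi_1,\xi_2,\xi_3)$ of $P_R$ over $\Lambda$. The $x$- and $y$-components of its boundary give
\[
\xi_3(w-1)=0,\qquad\xi_1(1+y+y^2)+\xi_2(1-z^5)=0 .
\]
Applying $\chi$, we get $\chi(\xi_3)=0$ and $3\chi(\xi_1)=0$. Now let the second expression act on the column vector $(0,1)^T$. This vector is killed by $1+y+y^2$, and $1-z^5$ sends it to $(-5,0)^T$. Hence $\chi(\xi_2)=0$, which proves the claim.

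Suppose that $P_S\approx P_R$. An isomorphism fixing $A$ is the identity of $\hat\pi$, so there is a simple equivalence between the two complexes over $\Lambda$. As $B=\emptyset$, it is the identity in degrees $0$ and $1$. Its matrix $\Phi$ in degree $2$ has trivial class in $\Wh(\Lambda)$, so $\det\chi(\Phi)=\pm\omega^j$ for some $0\leq j\leq4$. On the other hand, the rows of $\Phi-\diag(1,1,u)$ are 2-cycles. By the claim, $\det\chi(\Phi)=1+\omega-\omega^3$.

Thus $1+T-T^3\mp T^j$ is a multiple of the minimal polynomial $1+T+T^2+T^3+T^4$ of $\omega$ over $\mathbb F_7$. This is impossible: the first polynomial is nonzero, has degree at most $4$, and has coefficient zero at $T^2$ or at $T^4$.
\end{proof}

\end{document}
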